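# Untangling two systems of noncrossing curves with boundedly many crossings per pair

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(\alpha_1,\dots,\alpha_m)$ and $(\beta_1,\dots,\beta_n)$ be two systems of noncrossing curves on a compact surface, orientable or not, with any number of holes. We show that there is a self-homeomorphism $\varphi$, fixing the boundary pointwise, such that *every* $\alpha_i$ crosses *every* $\varphi(\beta_j)$ at most $C$ times, where $C$ is an absolute constant.

In particular, the $O((m+n)^4)$ bound of Matoušek, Sedgwick, Tancer and Wagner on the total number of crossings improves to the optimal $O(mn)$. The theorem also proves the strong, edge-by-edge form of Negami's conjecture on joint crossing numbers.

## 1. Introduction

Throughout, $\mathcal M$ is a compact connected surface of genus $g$ with $h\ge0$ boundary components, called *holes*. A *curve* is a properly embedded simple arc or simple closed curve. A system of curves is *almost-disjoint* if its members meet only in common endpoints. A *$\partial$-automorphism* is a self-homeomorphism of $\mathcal M$ that is the identity on $\partial\mathcal M$.

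Given almost-disjoint systems $A=(\alpha_1,\dots,\alpha_m)$ and $B=(\beta_1,\dots,\beta_n)$, we want a $\partial$-automorphism $\varphi$ for which $A$ and $\varphi(B)$ cross little. The worst-case minimum number of crossings is denoted by $f_{g,h}(m,n)$ for orientable surfaces and by $\hat f_{g,h}(m,n)$ for nonorientable ones. Matoušek, Sedgwick, Tancer and Wagner [MSTW] proved that both are $O((m+n)^4)$ and that $f_{0,h}(m,n)=O(mn)$. They gave an example needing $2mn$ crossings and suggested that $O(mn)$ always suffices. Geelen, Huynh and Richter [GHR] independently obtained exponential bounds under an additional hypothesis.

Earlier, Negami [Neg] had considered two graphs embedded in a closed surface. He gave the bound $O(g\,|E(G_1)|\,|E(G_2)|)$ and conjectured that the factor $g$ is unnecessary. Fuladi, Hubard and de Mesmay [FHM] repaired the nonorientable case of his proof, obtaining $O(g)$ crossings for each pair of edges. They also pointed out the stronger open problem of achieving $O(1)$ crossings for each pair.

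Such a constant was known when one graph is a canonical system of loops [LPVV, FHM] or an octagonal decomposition [CE]. The general case would follow from the universal shortest-path metrics proposed in [HKMT], but Bin, Fuladi, de Mesmay and Tinarrage [BFMT] have shown that these do not exist in large genus.

**The results.**

**Theorem 1.1.** *There is an absolute constant $C$ with the following property. For every surface $\mathcal M$ and all almost-disjoint systems $A,B$ on $\mathcal M$, there is a $\partial$-automorphism $\varphi$ such that each $\alpha_i$ crosses each $\varphi(\beta_j)$ at most $C$ times.*

**Corollary 1.2.**

(i) *$f_{g,h}(m,n)\le Cmn$ and $\hat f_{g,h}(m,n)\le Cmn$.*

(ii) *For any two graphs $G_1,G_2$ embedded in a closed surface, there is a self-homeomorphism $\varphi$ such that each edge of $G_1$ crosses each edge of $\varphi(G_2)$ at most $C$ times.*

For (ii), put the graphs in general position and remove a small disk around each vertex.

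Theorem 1.1 is the combination of three propositions. The first is implicit in [MSTW], and the third adapts reductions from that paper. The new work is in the second.

**Proposition 1.3 (Planar surfaces).** *Theorem 1.1 holds for spheres with holes.*

**Proposition 1.4 (One hole).** *Theorem 1.1 holds for systems of arcs on orientable surfaces with one hole.*

**Proposition 1.5 (Reduction).** *These two cases imply Theorem 1.1.*

Table 1 outlines the argument.

| Step | What is done | Section |
|---|---|---|
| 1 | Cut the surface into a planar part and an orientable part with one hole. | 2, 3 |
| 2 | Encode each system by a word, and split its dual graph into expanders. | 4 |
| 3 | Solve the case where one system consists almost entirely of small pieces. | 5 |
| 4 | Use up two large pieces together in random rounds, in which a given pair of curves rarely crosses. This needs a few auxiliary edges. | 6 |
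| 5 | Route the auxiliary edges through the expanders, and finish by Step 3. | 7 |

*Table 1: An outline of the proof.*

**Motivation.** A bound on the total number of crossings allows individual pairs of curves to cross very often. When a surface is cut along a decomposition, however, one wants to control how often each curve of the decomposition meets each edge of a given graph. By Corollary 1.2(ii), decompositions of every prescribed shape can be chosen with this number bounded.

**Further work.** Our constant is very large, and we do not determine the best one. It is at least $4$. Indeed, take a $3\times3$ array of holes in the sphere, and enclose the rows by the $\alpha_i$ and the columns by the $\beta_j$. Every pair must cross a positive even number of times. If all pairs crossed exactly twice, the six disks would yield a planar drawing of $K_{3,3}$.

## 2. Planar Surfaces

We call $A$ *red* and $B$ *blue*. The numbers of curves play no further role, so we reuse the symbols $m,n$. After an isotopy of $B$, we may discard a thin crossing-free collar and assume that all endpoints are distinct.

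We use the following observation several times.

**(T)** *Finitely many given points, at most one on each curve of $A$, are leaves of an embedded tree meeting each curve of $A$ only $O(1)$ times.*

To see this, take a spanning tree of the adjacency graph of the regions of $\mathcal M\setminus A$. Cross each curve used by it once, and make the required connections inside the regions.

*Proof of Proposition 1.3.* We use the grid drawing of Erten and Kobourov [EK], as in [MSTW]. Fill the holes with disks. By (T), there is a tree with one leaf slightly inside each disk. The boundary $\gamma_A$ of a thin neighborhood of this tree meets each disk in one arc and each red curve $O(1)$ times. Construct $\gamma_B$ similarly. Let $x_i$ and $y_i$ be the ranks of the $i$th disk along $\gamma_A$ and $\gamma_B$.

Choose an orientation-preserving homeomorphism $\theta_A$ to $\mathbb R^2\cup\{\infty\}$ that takes the $i$th disk to a tiny round disk centered at $(x_i,y_i)$, and takes $\gamma_A$ to an $x$-monotone line. On either side of this line the red arcs are disjoint chords of a disk. We may therefore draw each as two vertical segments leaving a large square, joined outside it. Closed red curves missing $\gamma_A$ are also placed above or below the square.

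Define $\theta_B$ in the same way with the axes exchanged. Each red piece crosses each blue piece at most four times.

Finally, adjust $\theta_B$ in thin collars of the disks so that it agrees with $\theta_A$ on their boundaries. Each blue end needs fewer than two turns, which adds $O(1)$ crossings per pair. Take $\varphi=\theta_A^{-1}\theta_B$. ∎

## 3. Reducing to Orientable Surfaces with One Hole

We now prove Proposition 1.5. Suppose that closed curves $\lambda_A$ and $\lambda_B$ cross each curve of $A$ and of $B$, respectively, $O(1)$ times, and that a $\partial$-automorphism takes $\lambda_B$ to $\lambda_A$. Apply it to $B$ and cut along $\lambda_A$. Each curve falls into $O(1)$ pieces, so it suffices to prove the theorem for the components of the cut surface.

### 3.1. Orientable Surfaces

By (T), take a tree with a leaf on each hole and on each closed red curve. A thin neighborhood of the tree and the holes is a planar surface. Let $\lambda_A$ be its new boundary curve. The other side of $\lambda_A$ has one hole, and its red pieces are arcs.

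Define $\lambda_B$ similarly. The classification of surfaces provides the required $\partial$-automorphism, and Propositions 1.3 and 1.4 apply to the two sides.

### 3.2. Nonorientable Surfaces

We use local orientations, following [MSTW, Section 5]. Fix an orientation of a collar of each hole. Regard the holes as vertices, and extend $A$ to a cellular graph in which each red curve is a single edge. Orient neighborhoods of the other vertices arbitrarily.

Mark the midpoint of every edge along which the orientations at its ends disagree. Each face boundary has an even number of marks, which we join by disjoint chords. The resulting multicurve $\Lambda$ crosses each red curve at most once. Its complement has an orientation that extends the given ones and reverses across $\Lambda$.

By (T), some simple closed curve meets all components of $\Lambda$ and crosses each red curve $O(1)$ times. Among its subarcs between consecutive points of $\Lambda$, select a family joining the components as a spanning tree. Take band sums along these subarcs, and reverse the orientation inside the bands. This gives a single curve $\lambda_A$ with the same orientation properties, crossing each red curve $O(1)$ times. It is nonseparating, since otherwise reversing one side would orient $\mathcal M$.

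Construct $\lambda_B$ with the same orientations at the holes. The two cut surfaces are connected and oriented, and have the same Euler characteristic. Its parity determines whether there are one or two new boundary circles.

On both surfaces, the gluing is an orientation-preserving free involution of the new boundary, exchanging the circles if there are two. These involutions are conjugate by an orientation-preserving map. By the classification of surfaces, that map and the identity on $\partial\mathcal M$ extend to a homeomorphism of the cut surfaces. It descends to a $\partial$-automorphism taking $\lambda_B$ to $\lambda_A$, and Section 3.1 finishes the proof. ∎

## 4. Quadratic Words

### 4.1. Cutting Along Chords

Words need not be reduced. A word is *quadratic* if every letter in it occurs exactly once with each exponent $\pm1$. We call its letters *chords* and their occurrences *ends*. Two chords are *interlaced* if their ends alternate.

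A *ribbon graph* is an oriented surface made of vertex disks and edge bands. Its *faces* are its boundary circles. A quadratic word $U$ is the boundary word of a one-face ribbon graph $H(U)$, whose corners are the gaps between cyclically consecutive letters. Its genus is denoted by $g(U)$, and its cycle rank is $2g(U)$.

For a set $E$ of chords, $g(E)$ is the genus of the word obtained by erasing all other letters. The following facts are standard; see [Mor] for the rank formula.

**(G1)** The number $2g(E)$ is the rank over $\mathbb F_2$ of the interlacement matrix of $E$. Hence omitting a chord lowers $g(E)$ by at most one, and for each $k\le g(E)$ some $2k$ chords of $E$ have genus $k$. Words of genus zero are freely trivial. The complement of a spanning tree of $H(U)$ has genus $g(U)$.

**(G2)** Dividing a quadratic word into $k$ intervals and permuting them changes its genus by at most $k$.

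**(G3)** Deleting two interlaced edges from $H(U)$ changes the boundary word by
$$X_0\,a\,X_1\,b\,X_2\,a^{-1}X_3\,b^{-1}X_4\ \longmapsto\ X_0X_3X_2X_1X_4 .$$
We call this *cutting the pair*. It lowers by one the genus of every set of chords containing the pair.

**(G4)** Deleting $j$ edges from a one-face graph leaves at most $j+1$ faces. By deleting at most $j$ more edges, each lying between different faces, we can make every component one-face.

Suppose that $U'$ arises from $U$ by cutting $k$ pairs. Give every uncut occurrence its own name, the same in $U$ and $U'$. Then $UU'^{-1}$ becomes a quadratic word, the *slab* of these cuts. The same cuts turn it into $U'U'^{-1}$, so its genus is $k$.

### 4.2. Diagrams

We use the familiar correspondence between words and surfaces; compare [Cul]. Letters are now red or blue.

A *diagram* for a cyclic word is a compact connected oriented surface with one boundary circle, carrying co-oriented curves labeled by letters. Curves of the same color are disjoint, and the boundary reads the word. The *multiplicity* of the diagram is the maximum, over pairs of letters, of the number of crossings carrying those two labels.

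A pair consisting of a red quadratic word $U$ and a blue quadratic word $V$, both of genus $g$, is *tame* if $UV$ has a diagram of genus at most $g$ and multiplicity $O(1)$. As usual, constants in conclusions depend only on the constants in the hypotheses.

**Proposition 4.1.** *Every such pair is tame.*

*Proof of Proposition 1.4 from Proposition 4.1.* Extend each system so that it cuts $\mathcal M$ into disks. The red and blue endpoints spell quadratic words $U,V$ of genus $g$. With at most four crossings per pair in a collar, we can sort the boundary word into $UV$. Attach a diagram given by Proposition 4.1 and discard its closed curves.

A neighborhood of the boundary and the red arcs is determined by $U$, and it already has genus $g$. Its complement in the diagram therefore consists of disks. Thus the diagram is homeomorphic to $\mathcal M$, relative to the boundary, by a map taking the red arcs to $A$. The same holds for the blue arcs and $B$. Composing one map with the inverse of the other gives $\varphi$. ∎

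We construct diagrams by three moves on collections of cyclic words, which we call *circles*:

- a *swap* of adjacent letters of different colors, which produces one crossing;
- insertion or cancellation of $aa^{-1}$;
- a *saddle*, which reconnects two gaps $X_1|X_2$ and $X_3|X_4$ as $X_1|X_4$ and $X_3|X_2$.

A sequence of moves from one circle to one circle with $2k$ saddles traces out a surface of genus $k$. By taking a boundary connected sum, we can also remove a subword for which we have a diagram.

If a red chord and a blue chord appear as $ab$ and $b^{-1}a^{-1}$, up to inverting letters, then one saddle and cancellation delete both from their ribbon graphs. This is a *joint cut*.

**Lemma 4.2 (Grid lemma).** *Let a circle contain an interval $P_1\cdots P_kQ_1\cdots Q_l$, with the $P_i$ red and the $Q_j$ blue. Let $E_i$ and $F_j$ be sets of chords with both ends in $P_i$ and $Q_j$, respectively. Suppose that a $0/1$ matrix has row sums $a_i\le g(E_i)$ and column sums $b_j\le g(F_j)$.*

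*Then joint cuts can cut $a_i$ pairs from each $E_i$ and $b_j$ pairs from each $F_j$, leaving the factors in their original order. All swaps take place within the interval, and each pair of letters is swapped $O(1)$ times.*

*Proof.* Move the blue factors one at a time past the red ones. When $Q_j$ meets $P_i$ and the entry $(i,j)$ is $1$, choose an interlaced pair in each of the current sets $E_i,F_j$. Interleave the two factors so that the four ends of one pair are aligned with those of the other. Make two joint cuts, and separate the factors again. By (G3), pairs are available as long as they are needed. At the end, move the blue factors back. ∎

Applying the lemma $g$ times with $k=l=1$ gives multiplicity $O(g)$. We may therefore assume that the genus is large whenever we prove tameness.

### 4.3. Splitting a Word

A substitution of words for letters is *bounded* if it preserves colors and each letter occurs $O(1)$ times in all the images together. Replacing curves by parallel copies applies the substitution to a diagram, and increases its multiplicity by only a constant factor.

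A quadratic word $\widetilde U$ *covers* $U$ if they have the same genus and a bounded substitution takes $\widetilde U$ to a word freely equal to $U$. In proving tameness, we may replace either word by a cover.

A *split word* is a quadratic word $T_0U_1T_1\cdots U_kT_k$ in which the *pieces* $U_i$ are quadratic and the *skeleton* $T_0\cdots T_k$ has genus zero. Its genus is the sum of the genera of its pieces. Replacing pieces by split covers gives another split cover.

**Lemma 4.3.** *Let $H_1,\dots,H_k$ be vertex-disjoint one-face subgraphs of $H(U)$. Then $U$ has a split cover whose pieces are boundary words of the $H_i$ and one extra piece.*

*Proof.* Add edges forming a spanning tree after the $H_i$ are contracted. This gives a one-face spanning subgraph $H^*$. The other edges can be cut in interlaced pairs, because deleting a nonempty set of pairwise noninterlaced edges would leave several faces. Let $U^*$ be the resulting word. In $U=(UU^{*-1})U^*$, take the slab as the extra piece.

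In $U^*$, the letters of $H_i$ spell a boundary word $U_i$ of $H_i$. The letters of different $H_i$ and of the added bridges form a noncrossing partition of the positions. Insert $U_i^{-1}U_i$ after the last letter of $H_i$, and give the letters of the inserted $U_i$ new names. These inserted copies are the pieces. What remains has no interlaced chords. ∎

A graph is a *$\phi$-expander* if at least $\phi|Q|$ edges leave every set $Q$ containing at most half of its vertices. A subcubic $\phi$-expander with $n$ vertices has diameter $O(\phi^{-1}\log 2n)$.

**Lemma 4.4.** *Let $U$ have genus $g\ge1$.*

(a) *For $0<\phi<1$, it has a split cover with one extra piece of genus $O(\phi g\log 2g)$, whose other pieces are boundary words of subcubic $\phi$-expanders with at most $4g$ vertices in total.*

(b) *It has a split cover with $\Omega(g/\log^2 2g)$ pieces of genus one and one extra piece.*

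*Proof.* Remove leaves of $H(U)$, suppress vertices of degree two, and split vertices of degree greater than three. We obtain a cubic one-face graph with $4g-2$ vertices. Its word, conjugated by one new letter, covers $U$. We work in this graph.

For (a), we use the usual recursive removal of sparse cuts [KVV]. While a component has a set $Q$ violating expansion, delete the edges leaving $Q$ and apply (G4). Charge $2\phi$ to each vertex of $Q$. A vertex is charged only when its component shrinks by at least half, so $O(\phi g\log2g)$ edges are deleted. Now apply Lemma 4.3.

For (b), take a maximal family of vertex-disjoint one-face subgraphs of genus one and size $O(\log^2 2g)$. Suppose that it has fewer than $c_0g/\log^2 2g$ members, where $c_0$ is small. Delete all edges meeting them, apply (G4), and decompose as above with $\phi$ a small constant times $1/\log 2g$.

Some resulting expander has positive genus. After a breadth-first spanning tree is contracted, it has two interlaced loops. These two edges and the subtree spanned by their ends give another member of the family, a contradiction. Lemma 4.3 completes the proof. ∎

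## 5. Fragile Words

A word is *$(w,t)$-fragile* if it has a split cover in which the pieces of genus greater than $t$ have total genus at most $w$. Here $t\ge1$. This section proves the following.

**Proposition 5.1.** *If $U,V$ have genus $G$ and $U$ is $(G/\log^3G,\ G^{1/10})$-fragile, then $(U,V)$ is tame.*

### 5.1. Two Fragile Words

**Lemma 5.2.** *Suppose that $U,V$ have genus $G$ and are $(G/\log^3G,t)$-fragile and $(G/\log^3G,t')$-fragile, respectively. If $tt'\le G/2$, then $(U,V)$ is tame.*

*Proof.* Pass to the split covers and apply Lemma 4.4(b) to their small pieces. Each color now has $\Omega(G/\log^2G)$ pieces of genus one. Assign to every large piece as many genus-one pieces of the other color as its genus, using none twice.

The genera $a_i\le t$ and $b_j\le t'$ of the remaining pieces have a common sum $\Sigma\ge G/2$. By the Gale–Ryser theorem, they are the margins of a $0/1$ matrix if any $k$ of the $a_i$ sum to at most $\sum_j\min(b_j,k)$. This is clear for $k\ge t'$. For $k<t'$, the latter sum is at least $k\Sigma/t'\ge kt$.

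Lemma 4.2, with zero rows and columns for the skeleton intervals, now uses $2G$ saddles to reduce both words to genus zero. ∎

### 5.2. Finding Blocks

Fix $\beta=1/100$ and $\eta=\beta^2/30$. For a large integer $m$, put
$$\lambda=\lceil m^{\beta/10}\rceil,\qquad u=2\lambda+1,\qquad T=\lceil um^\eta\rceil,$$
$$K_0=\lfloor m^{1/2-\beta/2}\rfloor,\qquad K_1=\lceil m^{1/2+\beta}\rceil .$$

Let $E$ be a set of $2m$ chords of genus $m$ in a linear word. Divide its ends into $K$ consecutive groups of sizes as equal as possible. The intervals spanned by the groups are the *segments*.

Let $N(K)$ be the number of unordered pairs of segments, possibly equal, that are joined by a chord of $E$. A *block* is a set of $u$ segments such that the chords of $E$ with both ends in these segments have genus at least $T$.

**Lemma 5.3.** *If $K\in\{K_0,K_1\}$ and $N(K)\le m^{1-\beta}$, then there are $\Omega(K/u)$ disjoint blocks. The hypothesis always holds for $K=K_0$.*

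*Proof.* The last assertion follows from $N(K_0)\le K_0^2$.

Write $N=N(K)$ and choose blocks greedily. While at most $K/20$ segments are used, the chords avoiding them have genus at least $m/2$, by (G1). Erase all other letters. It suffices to find at most $u$ unused segments spanning genus at least $T$, since we can add further unused segments. We may assume that no set of at most two segments does so.

*Removing loops.* Call a chord a loop if both its ends lie in one segment $\sigma$. It can be interlaced only with chords having an end in $\sigma$. In the rows of the interlacement matrix belonging to these loops, group the columns by the segment containing the other end. Each group has rank less than $2T$. Thus all loop rows together have rank at most $4NT$, and erasing the loops lowers the genus by at most $4NT$.

*Finding many runs.* Label each remaining end by the segment containing its partner. A *run* is a maximal interval of equal labels within a segment. By permuting the runs, we can gather the chords between each pair of segments into a separate interval, keeping their order. The resulting word has genus at most $NT$.

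By (G2), there are at least $m/2-5NT\ge m/4$ runs. There are at most $2N$ pairs consisting of a segment and a label in it. Hence some segment $\sigma$ has $d\ge2$ different labels and at least $dm^\beta/8$ runs.

*Selecting few labels.* We borrow the division into phases used in the analysis of paging. Divide $\sigma$ greedily into maximal intervals with at most $k$ different labels. Call them $k$-phases, and let $p(k)$ be their number.

Let $J$ be least with $\lambda^J\ge d$, so $1\le J\le10/\beta$. The quantity $\lambda^jp(\lambda^j)$ is at least $dm^\beta/8$ for $j=0$ and at most $\lambda d$ for $j=J$. Therefore some $k=\lambda^j$ satisfies
$$p(k)\ge\tau\lambda\,p(\lambda k),\qquad\text{where }\tau=m^{\beta^2/20}.$$
So some $\lambda k$-phase $I$ contains the beginnings of at least $\tau\lambda$ different $k$-phases. Taking every other one together with the next symbol gives $\Omega(\tau\lambda)$ disjoint subintervals of $I$, each with $k+1$ labels.

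Sample $2\lambda$ labels independently and uniformly from the at most $\lambda k$ labels of $I$. Each subinterval contains two different sampled labels with probability at least $1/9$. Indeed, split its labels into two sets of size at least $k/2$; the first $\lambda$ samples hit the first set with probability at least $1/3$, and likewise for the second.

For some sample, the ends with sampled labels therefore form $L=\Omega(\tau\lambda)$ runs. Keep one chord from each run. These $L$ chords use at most $u$ segments, and consecutive ends in $\sigma$ have different labels.

*Computing the genus.* Consider the ribbon graph of the word formed by these chords. At most $u$ vertices have a corner between two segments. Around every other vertex, the corners lie alternately inside and outside $\sigma$. Such a vertex cannot have degree two, since consecutive labels differ, so it has at least two corners inside $\sigma$.

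There are thus at most $L/2+u$ vertices. Euler's formula gives genus at least $L/4-u/2\ge T$. ∎

### 5.3. One Fragile Word

*Proof of Proposition 5.1.* Pass to a split cover of $U$. Apply Lemma 4.4(b) to its small pieces and to $V$. By Lemma 4.2, use up the large red pieces against blue pieces of genus one.

All red pieces now have genus at most $G^{1/10}$. Reserve $m=\lceil\sqrt G\rceil$ red pieces of genus one. Put $s=\lceil G^{1/8}\rceil$. Divide the red word, without dividing pieces, into intervals whose unreserved pieces have total genus between $s$ and $3s$.

We treat these intervals from left to right, moving the blue word along. Let $P$ be the next interval, and let $s'$ be the total genus of its unreserved pieces. Because of the reserved pieces, the current blue word $V$ has genus at least $m$.

We claim that we can cut $s'$ pairs from $V$ with an $(O(sm^{-\eta}),T)$-fragile slab. Use Lemma 5.3 with $K=K_0$ to obtain $k=\lceil6s/T\rceil$ disjoint blocks. In each, choose $2T$ chords of genus $T$. By (G2), their union has genus at least $kT-ku\ge3s$. Cut $s'$ pairs from this union, obtaining $V'$.

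Before forming the slab, insert a dummy uncut symbol at both ends of each of the $ku$ segments. This replaces the slab by a cover. Let $\Gamma$ be the graph obtained from a path spelling $V$, with the dummies, by identifying the two edges of each cut chord. By (G3), $V'$ is a walk in $\Gamma$ with the same ends. Hence the graph of the slab maps onto $\Gamma$, bijectively on edges.

Each identification raises the cycle rank by at most one. After the $2ku$ dummy edges are deleted, the components of $\Gamma$ therefore have cycle rank at most $2T$, and so do those of the graph of the slab. By (G4) and Lemma 4.3, the slab is $(2ku,T)$-fragile. This proves the claim.

Let $\bar P$ be $P$ with its unreserved pieces erased. Insertions and $O(1)$ swaps per pair turn $PV$ into
$$(P\bar P^{-1})(VV'^{-1})\,\bar PV'.$$
After renaming, the first factor is a split word of genus $s'$ with pieces of genus at most $G^{1/10}$, and the second is the slab. Since $TG^{1/10}\le s/2$, Lemma 5.2 removes these two factors using genus at most $s'$.

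Each red letter occurs in at most two of the intervals $P$, so the multiplicity remains $O(1)$. Finally, Lemma 4.2 uses up the reserved pieces against what is left of the blue word. The total genus used is at most $G$. ∎

## 6. Cutting Many Chords with Few Crossings

Consider a collection of circles whose red letters spell the faces of a red ribbon graph and whose blue letters spell those of a blue one. Every gap then has a red vertex and a blue vertex.

Besides swaps and joint cuts, we use a *splice*. It takes new letters $x$ (red) and $y$ (blue) and reconnects two gaps by
$$X_1|X_2,\quad X_3|X_4\ \longmapsto\ X_1\,xy\,X_4,\quad X_3\,y^{-1}x^{-1}X_2 .$$
This is an insertion followed by one saddle. It adds to each ribbon graph an edge between the corners of the two gaps. None of the three operations changes the vertex sets.

A circle is *sorted* if it is a red word followed by a blue word. The gap after the red word is its *contact*.

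**Proposition 6.1 (One round).** *Let $c=\eta/2$ and let $m$ be large. Suppose that we have a single sorted circle. Let $U^0,V^0$ be quadratic intervals of its red and blue cyclic words, containing the corners of the contact. Let $E$ and $F$ be sets of $2m$ chords of genus $m$ in $U^0$ and $V^0$.*

*Then there are a number $k\ge1$ and a random sequence of swaps, joint cuts and splices, ending with a single sorted circle, with the following properties.*

(i) *There are at least $k$ joint cuts, all using chords of $E$ and $F$, and at most $km^{-c}$ splices.*

(ii) *New edges are attached only at the vertices of the initial contact and at endpoints of edges of $E\cup F$. The contact and each such edge account for $O(1)$ new ends. The final contact is at endpoints of edges of $E$ and $F$ that have received new ends. The complements of $U^0$ and $V^0$ remain intact as intervals of the two cyclic words, and the contact stays outside their interiors.*

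(iii) *Each pair of letters is swapped $O(1)$ times. Two letters present before the round are swapped only if they belong to $U^0$ and $V^0$, and then with probability at most $km^{-1-c}$.*

### 6.1. Moving Intervals

We first describe three operations on a sorted *main circle*. Each uses $O(1)$ splices. Every swap in it involves a letter created by that operation, and no pair is swapped more than $O(1)$ times.

*Relocation.* In the circle $U_1U_2V_1V_2$, splice $U_1|U_2$ with $V_1|V_2$, and $U_2|V_1$ with $V_2|U_1$. We obtain
$$U_2\,x'y'\,U_1\,xy\,V_2\,y'^{-1}x'^{-1}\,V_1\,y^{-1}x^{-1}.$$
Moving only new letters gives
$$(U_2\,x'\,U_1\,xx'^{-1}x^{-1})\,(V_2\,y'^{-1}\,V_1\,y^{-1}y'y).$$
The contact has moved to the beginnings of $U_2$ and $V_2$. In each color, the old letters keep their cyclic order.

*Extraction.* Given a red interval $P$ and a blue interval $Q$, relocate the contact to the end of $P$ and the beginning of $Q$. Count the three new letters following $P$ as part of it. Splice the gap before $P$ with the gap after $Q$. This splits off the sorted circle $(x^{-1}P)(Qy^{-1})$ and leaves the main circle sorted.

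*Absorption.* Given the main circle $UV$ and another sorted circle $PQ$, splice $U|V$ with $Q|P$. Moving only new letters gives
$$(x^{-1}UxP)(Qy^{-1}Vy).$$
The new contact is that of the absorbed circle.

New edges are attached only at the previous contact and at the ends of the intervals being handled. Every operation moves the contact to such ends, so new edges do not accumulate at one contact. This will give (ii) in both cases below.

### 6.2. Few Joined Pairs of Segments

Suppose that $N(K_1)\le m^{1-\beta}$ for one of $E,F$. By Lemma 5.3, one color has $\Omega(K_1/u)$ disjoint blocks and the other has $\Omega(K_0/u)$. Choose $T$ blocks of each color uniformly at random, independently for the two colors.

Extract their segments in red–blue pairs and then absorb them. Choose the pairing and the order so that the segments of each block become consecutive and keep their original order. The red blocks now form a suffix of the red word and the blue blocks a prefix of the blue word, with only new letters between the segments.

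Apply Lemma 4.2 with the $T\times T$ all-ones matrix. There are $k=2T^2$ joint cuts and $O(Tu)=O(km^{-\eta})$ splices. Two old letters are swapped only if both occur in chosen blocks, which has probability
$$O\!\left(\frac{T^2u^2}{K_0K_1}\right)=O(km^{-1-3\beta/10}).$$
This proves Proposition 6.1 in this case.

### 6.3. Many Joined Pairs of Segments

Now suppose that $N(K_1)>m^{1-\beta}$ for both colors. Put
$$N_0=\lceil m^{1-\beta}/2\rceil,\quad \ell=\lceil m^\beta\rceil,\quad D=\lfloor N_0/(K_1\ell)\rfloor,\quad W=\lceil m^{20\beta}\rceil .$$

**Sites.** In each color, mark $N_0$ chords joining distinct pairs of distinct segments. Within each segment, divide the marked ends into consecutive groups of $D$, the last possibly smaller. Enlarge the groups to abutting intervals, called *sites*. Each site stops at its last marked end, and the first site starts at its first marked end.

The marked chords form a simple graph of maximum degree at most $D$ on the sites. The number $S$ of red sites satisfies
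$$2N_0\le SD\le2N_0(1+1/\ell),$$
and so does the number $S'$ of blue sites. Thus $S,S'=\Theta(m^{1/2+2\beta})$.

Put $q=D/S$ and $q'=D/S'$; both are $\Theta(m^{-5\beta})$. A uniform red site is adjacent to a given one with probability at most $q$. Two independent uniform red sites are adjacent with probability at least $(1-1/\ell)q$. The same holds in blue with $q'$.

**Wires and matchings.** A *window* consists of $\ell$ cyclically consecutive sites of one color. For each *wire* $v\in\{1,\dots,W\}$, choose a red and a blue window, all uniformly and independently. With probability $1-O(W^2\ell/S)=1-o(1)$, the windows are disjoint and none wraps around from the last site to the first. We condition on this only at the end.

For $1\le i\le\ell$, define a graph $\Gamma_i$ on the wires. Two wires are adjacent if their $i$th red sites are adjacent and their $i$th blue sites are adjacent. Put
$$\Delta=\lceil(1+1/\ell)Wqq'\rceil=\Theta(m^{10\beta}).$$
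By Chernoff's inequality, all $\Gamma_i$ have maximum degree less than $\Delta$, except with probability at most $W\ell e^{-\Omega(\Delta/\ell^2)}$.

If $\Gamma_i$ has this property, use Vizing's theorem to color its edges properly with $\Delta$ colors, and let $M_i$ be a uniformly random color class. Otherwise let $M_i$ be empty. Given the windows, these choices are independent, and every edge is chosen with probability at most $1/\Delta$. A given wire is matched in $M_i$ with probability $1-O(1/\ell)$.

**Tracks.** From each wire $v_0$ starts a *track* $v_0,v_1,\dots,v_\ell$. Here $v_i$ is the partner of $v_{i-1}$ in $M_i$, or is $v_{i-1}$ itself if that wire is unmatched.

Break every track before and after each unmatched step. If one of the remaining parts visits a wire twice, break that part into single steps. Call the resulting parts *stretches*. Each is a single unmatched step or a path through distinct wires.

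The expected number of unmatched steps is $O(W)$. A given track returns along a matching edge to an earlier wire with probability at most $\ell^2/\Delta$. So the expected number of stretches is $O(W+W\ell^3/\Delta)=O(W)$.

With probability at least $1/2$, therefore, the windows are disjoint, none wraps around, and there are $O(W)$ stretches. Call this event $\mathcal G$. On $\mathcal G$, the matchings have at least $k=W\ell/3$ edges in total.

**The moves.** Assume $\mathcal G$. For each wire, extract its two windows and interleave their sites as $P_1Q_1\cdots P_\ell Q_\ell$. New letters within a window are counted with a neighboring site. Call $P_iQ_i$ the $i$th *cell* of the wire.

For each edge of $M_i$, a red chord and a blue chord join the two corresponding cells. Align their ends by swaps inside these cells and make a joint cut. A circle entering one of the two cells now leaves through the other. Hence the circles follow the tracks, and each stretch is an interval of a circle.

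Sort each stretch and split it off by splicing its two end gaps. The circles left behind contain only new letters. Sort each of them, opening it at a gap where a stretch was attached. Finally, absorb all these circles and all the stretches into the main circle.

This uses $O(W)$ splices, and each boundary of a chosen site receives $O(1)$ new ends. Each pair of letters is swapped $O(1)$ times. Two old occurrences are swapped only if they lie in the same wire or in the same stretch.

**The probability of a swap.** Fix a red site $\sigma$ and a blue site $\sigma'$, and work without conditioning. They lie in the same wire with probability at most $W\ell^2/(SS')$. This also covers unmatched steps.

If they meet the same stretch of matched steps, then there are $i\le j$ and distinct wires $v_{i-1},\dots,v_j$ with $v_{s-1}v_s\in M_s$ for $i\le s\le j$. One of $\sigma,\sigma'$ is the $i$th site of $v_{i-1}$ or $v_i$, and the other is the $j$th site of $v_{j-1}$ or $v_j$. There are $O(\ell^2)$ choices of $i,j$ and of these alternatives.

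Fix such a choice and the wires, and put $r=j-i+1$. Expose the red windows outward along the path, starting with the one required to contain $\sigma$. The red requirements hold with probability at most $q^r/S$. Independently, the blue ones hold with probability at most $q'^r/S'$. Given the windows, all $r$ matching edges are chosen with probability at most $\Delta^{-r}$. Summing over the wires gives
$$\frac{W^{r+1}(qq')^r}{SS'\Delta^r}\le\frac{W}{SS'}.$$

Conditioning on $\mathcal G$ at most doubles probabilities. Two old letters are thus swapped with probability
$$O\!\left(\frac{W\ell^2}{SS'}\right)=O(km^{-1-3\beta}).$$
This completes the proof of Proposition 6.1. ∎

## 7. Reducing the General Case to the Fragile One

A joint cut spends a saddle and lowers the cycle ranks, but a splice spends a saddle and raises them. We recover this loss by replacing every new edge with a suitable path of old edges.

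### 7.1. Routing the New Edges

**Lemma 7.1.** *Let $H$ be a subcubic ribbon graph with $n$ vertices that is a $\phi$-expander, where $n$ is large and $n^{-1/100}\le\phi\le1/\log^2n$. Put $\psi=\phi^3$. There are a connected spanning subgraph $H_0$ of cycle rank at most $3\phi n$, and disjoint vertex sets called districts, each of size $O(1/\psi)$ and together covering all but $\psi n$ vertices, with the following property.*

*Attach at most $\psi^7n$ new edges to $H_0$, with all ends in districts and $O(1)$ ends in each. Then the resulting ribbon surface contains pairwise disjoint simple closed curves $\gamma_x$, one for each new edge $x$. The curve $\gamma_x$ runs once through $x$ and through no other new edge. Together the curves run $O(1)$ times through each edge of $H_0$.*

*Proof.* *A sparse expander.* Let $H_0$ consist of a spanning tree and a random set of edges, each chosen with probability $\phi$. With probability at least $1/2$, at most $3\phi n$ edges are chosen.

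Suppose that $|Q|\le n/2$ and that only $j<\psi|Q|$ tree edges leave $Q$. The expected number of chosen edges leaving $Q$ is at least $\phi^2|Q|>j/\phi$. So fewer than $\psi|Q|$ are chosen with probability at most $e^{-j/(8\phi)}$. For each $j\ge1$ there are at most $2n^j$ such sets. By the union bound, we can choose $H_0$ to be a $\psi$-expander.

*A network.* Let $p$ be a power of two with $\psi^5n\le p<2\psi^5n$. The Beneš network has $O(p\log p)$ nodes, maximum degree four, $p$ inputs and $p$ outputs. It realizes every bijection from inputs to outputs by vertex-disjoint paths [Lei, Section 3.2]. After we add a perfect matching on the outputs, any disjoint pairs of inputs can be joined by vertex-disjoint paths.

We embed this network as a minor of $H_0$ by the argument of Plotkin, Rao and Smith [PRS]; see also [Kri, Section 8]. Maintain a partition $X\cup Y\cup Z$ of the vertices, initially with all of them in $Y$. The set $X$ is the union of the branch sets of the currently embedded nodes. Write $e(\cdot,\cdot)$ for numbers of edges in $H_0$, and repeatedly apply the first available rule.

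1. If $Q\subseteq Y$ has $|Q|\le|Y|/2$ and $e(Q,Y\setminus Q)<\psi|Q|/2$, move $Q$ to $Z$.
2. If a branch set has no neighbor in $Y$, move it to $Z$ and regard its node as unembedded.
3. If a node is unembedded, give it a connected branch set in $Y$ adjacent to those of its embedded neighbors, and move this set to $X$.

In rule 3, $H_0[Y]$ is a $\psi/2$-expander, so $O(\psi^{-1}\log n)$ vertices suffice. Hence $|X|=O(\psi^4n\log^2n)$ at all times. Vertices never return to $Y$ or leave $Z$, so the process stops.

The rules preserve $e(Z,Y)\le\psi|Z|/2$. While $|Z|\le0.6n$, expansion gives
$$\tfrac23\psi|Z|\le\tfrac12\psi|Z|+3|X|,$$
and so $|Z|\le18|X|/\psi=o(n)$. One step adds at most $n/2$ vertices to $Z$, so this bound persists by induction.

At the end, the whole network is embedded, $H_0[Y]$ is a $\psi/2$-expander, and $|Y|\ge(1-\psi)n$. For every input, choose an edge from its branch set to $Y$, called a *gate*. Partition a spanning tree of $H_0[Y]$ into connected districts of sizes between $1/\psi$ and $O(1/\psi)$.

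*The curves.* We send one unit of flow from each end of a new edge through $H_0[Y]$ to the gates. Gates have capacity one, and edges have a large constant capacity. We check the cut condition for $Q\subseteq Y$.

If $|Q|\le|Y|/2$, then at most $\psi|Q|+e(Q,Y\setminus Q)\le3e(Q,Y\setminus Q)$ districts meet $Q$, and each supplies $O(1)$ units.

If $|Q|>|Y|/2$, then either $Q$ meets at least $p/2$ gates, or $|Y\setminus Q|\ge p/6$ and $e(Q,Y\setminus Q)\ge\psi p/12$. In both cases the capacity exceeds the total supply, which is at most $2\psi^7n$.

Thus an integral flow exists. Draw it as parallel oriented strands in the edge bands. In each vertex disk, equally many strands enter and leave, so we can match entering to leaving strands without crossings. Discard closed strands. We obtain disjoint arcs from the ends of the new edges to distinct gates.

For each new edge, join its two gates through the network. These paths can be chosen disjoint, and they complete the curves $\gamma_x$. ∎

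### 7.2. Proof of Proposition 4.1

Let $g$ be large, and put $\phi=g^{-c/600}$ and $\psi=\phi^3$.

**Preparation.** Apply Lemma 4.4(b) to each word, and then Lemma 4.4(a) to the extra piece. Each word is now split into:

- $\Omega(g/\log^2g)$ pieces of genus one, which we leave untouched;
- one extra piece of genus $O(\phi g\log g)$;
- subcubic $\phi$-expanders with at most $4g$ vertices in total.

Call an expander piece *large* if it has $n\ge g^{1/20}$ vertices. In each large piece, fix $H_0$ and the districts from Lemma 7.1. A large piece is *active* while its current genus is at least $5\phi n$.

**The rounds.** While both colors have active pieces, consider the leftmost active piece of each color. When we first reach a piece, we use swaps to advance the contact along its word to a vertex in one of its districts. The contact advances through the pieces in order, so this costs $O(1)$ swaps per pair in total.

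Let the two current pieces have $n$ and $n'$ vertices, and put $m=\lfloor\psi^3\min(n,n')\rfloor$. Then $m\ge g^{1/21}$, and so $m^{-c}\le\psi^8$. We apply Proposition 6.1 to these pieces, choosing $E$ as follows and $F$ in the same way.

A district is *fresh* if no new edge has been attached to it. An edge is *available* if it is an original edge outside $H_0$ with both endpoints in fresh districts. We cut only available edges. By Proposition 6.1(i), the piece therefore receives at most $2n\psi^8\le\psi^7n$ new edges over all rounds.

Fix a spanning tree of $H_0$. The unavailable edges outside this tree number at most
$$3\phi n+\psi^7n+3\psi n+O(\psi^6n)\le4\phi n .$$
The four terms count edges of $H_0$, new edges, edges meeting vertices outside the districts, and edges meeting districts that are not fresh. By (G1), the available edges have genus at least $\phi n$.

Partition them greedily into $O(1/\psi)$ classes, so that each district meets at most one edge of each class. The rank of a matrix is at most the sum of the ranks of its blocks. Hence the union of some two classes has genus $\Omega(\psi^2\phi n)\ge m$. Choose $E$ in this union with $2m$ chords and genus $m$.

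By Proposition 6.1(ii), a district receives $O(1)$ new ends in the round in which it ceases to be fresh. It can receive more only in the next round on that piece, by holding the initial contact. So the hypothesis of Lemma 7.1 holds throughout.

Every round cuts original edges, so the process stops. By symmetry, assume that no red piece is then active. Return the contact to the beginnings of the split words, using $O(1)$ more swaps per pair.

**Counting crossings.** Fix a red and a blue letter, numbering the new letters of each piece in order of creation. The rounds that create them swap them $O(1)$ times.

Any other round can swap them only if it works on their two pieces. By Proposition 6.1(i) and (iii), the conditional probabilities of a swap in these rounds always sum to at most
$$2\min(n,n')\,m^{-1-c}\le4\psi^5\le\psi .$$
Conditioning successively on the rounds in which swaps occur shows that $s$ such rounds occur with probability at most $\psi^s$.

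There are $O(g^2)$ pairs of letters in large pieces, and $\psi=g^{-c/200}$. For a sufficiently large absolute constant $s$, the union bound gives an outcome in which every pair is swapped $O(1)$ times. Fix this outcome.

**Recovering the genus.** Consider a large piece of either color. Suppose that it had genus $g_i$, lost $k_i$ edges and gained $w_i$ edges. Its final ribbon surface has one boundary circle and genus $g_i-(k_i-w_i)/2$.

This surface contains $H_0$, and hence the curves $\gamma_x$ of Lemma 7.1. Write the walk traced by $\gamma_x$ as $x\pi_x^{-1}$, where $\pi_x$ is a walk in $H_0$. The substitution $x\mapsto\pi_x$, fixing the original letters, is bounded. It defines a map from the surface to a wedge of circles under which every $\gamma_x$ is null-homotopic.

The $\gamma_x$ are disjoint. They are also homologically independent, since each has an edge of its own. The surface has only one boundary circle, so their union does not separate it. Cutting along them and filling in disks shows that the substituted boundary word bounds a surface, mapped to the wedge, of genus
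$$g_i-\frac{k_i-w_i}{2}-w_i=g_i-\frac{k_i+w_i}{2}.$$

Make this map transverse to a point on each circle of the wedge. The preimage arcs pair up the occurrences in the substituted word. Giving each arc its own letter expresses that word as the image, under a bounded substitution, of a quadratic word of at most this genus. We make the genus exact by appending commutators of new letters that map to the empty word.

**Conclusion.** Do this in every large piece. If the process used $2r$ saddles, then $\sum_i(k_i+w_i)=2r$ in each color. We therefore obtain split words $U^*,V^*$ of the same genus $G=g-r$. The untouched pieces ensure that $G=\Omega(g/\log^2g)$.

In $U^*$, the extra piece and the former large pieces have total genus $O(\phi g\log g)\le G/\log^3G$. Every other piece has genus at most $g^{1/20}\le G^{1/10}$. By Proposition 5.1, $(U^*,V^*)$ is tame. So the substituted final circle has a diagram of genus at most $G$ and multiplicity $O(1)$.

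Apply the substitutions $x\mapsto\pi_x$ to the surface traced out by our moves. Its initial boundary word is unchanged, its genus is $r$, and its multiplicity is still $O(1)$. Attaching the diagram just found gives a diagram of genus at most $r+G=g$ and multiplicity $O(1)$.

This proves Proposition 4.1, and with it Theorem 1.1. ∎
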